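\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\overline{\mathbb{E}}}
\newcommand{\bP}{\overline{\mathbb{P}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\av}[1]{\langle #1\rangle_L}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ent}{Ent}
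\DeclareMathOperator{\dv}{div}

\title{The Stefan Problem as Hydrodynamic Limit of a Kac Lattice Gas with Liquid--Vapour Coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We study the Kawasaki dynamics of a lattice gas with an attractive Kac potential of range $\ell$ on a torus of side $N$, in dimension $d\ge2$ and at any temperature below the mean--field critical one. The model is of non--gradient type and has a liquid and a vapour phase. We prove that under diffusive scaling the particle density converges to the solution of the two--phase Stefan problem, the law predicted by Giacomin and Lebowitz. For well--prepared initial laws this holds whenever $1\ll\ell\ll N$. If $1\ll\ell^d\ll\log N$, it holds for all initial laws with a macroscopic profile. The proof uses the convolution structure of the interaction to replace the non--monotone chemical potential by a monotone one. This yields a rigidity property of mean--field equilibria, which we combine with a Peierls argument and an explicit decomposition of the microscopic current.
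\end{abstract}

\noindent\textit{Key words:} Hydrodynamic limit, Kawasaki dynamics, Kac potential, phase transition, Stefan problem

\medskip\noindent\textit{AMS subject classifications:} 60K35, 82C22, 82C26, 80A22

\section{Introduction}

A basic task of statistical mechanics is to derive macroscopic diffusion laws from conservative particle dynamics. If the system can split into a liquid and a vapour, the expected law is a Stefan problem. The entropy method of Guo, Papanicolaou \& Varadhan \cite{GPV} applies to gradient systems, whose microscopic current is a discrete gradient. Rezakhanlou extended it to interacting diffusions with phase transitions \cite{Rez}, and Stefan problems have been obtained from special gradient lattice gases, see e.g.\ \cite{BES}. The Kawasaki dynamics of an interacting lattice gas is in general not of gradient type. Its hydrodynamic limit was established by Varadhan \& Yau \cite{VY} under mixing conditions that exclude phase coexistence.

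For Kac potentials, which are weak and have a long range $\ell$, the equilibrium theory goes back to Lebowitz \& Penrose \cite{LP}. They justified the Maxwell construction by letting first the volume and then $\ell$ tend to infinity. Giacomin \& Lebowitz showed that on the scale $\ell$ the density obeys a nonlocal Cahn--Hilliard equation \cite{GL1}. On larger diffusive scales they found the Stefan problem by formal asymptotics \cite{GL2}. The rigorous results for particle systems on such scales that we know of concern profiles which stay in one, possibly metastable, phase \cite{LOP,Gia,Yau}. For the deterministic equations we refer to the stationary one--dimensional Stefan limit in \cite{DPT}, to the Stefan limits of local Cahn--Hilliard equations in one dimension \cite{BBMN,Del}, and to the discussion in \cite{KMW}.

In this paper we derive the Stefan problem directly from the Kac lattice gas. To our knowledge this has not been done before. For well--prepared data the range may grow at any rate $1\ll\ell\ll N$. For slowly growing ranges, including the order of limits of Lebowitz \& Penrose, no preparation is needed. A theorem on the nonlocal Cahn--Hilliard equation would give neither statement. Combined with \cite{GL1} it would only cover ratios $N/\ell$ that diverge sufficiently slowly, and it would not see the thermal fluctuations that destroy metastable states.

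Our starting point is an idea of Rohde \& von Wolff \cite{RvW} from the homogenization of liquid--vapour flow. They move the local part of a nonlocal capillarity term into the pressure. The resulting generalized pressure is monotone, and the remaining convolution is compact. The same splitting makes our equilibrium equation compact and order preserving. We deduce that an equilibrium profile is constant as soon as its average over one large cube lies outside the coexistence interval. Two further steps are needed for the particle system. A Peierls argument shows that thermal defects cannot separate a stable phase from a metastable one. A rejection sampling formula writes the current as a gradient plus terms that are small in the pure phases, and so takes the place of the non--gradient method.

Several tools are borrowed. Comparing chemical potentials instead of densities is an idea of \cite{Rez}, long jumps are used as in \cite{SY,Qua}, and our concentration estimate is a variant of the exchangeable pair argument of \cite{Cha}. The final energy argument follows the scheme of Sandier \& Serfaty \cite{SS}, which was applied to the Stefan limit in \cite{BBMN} and to the exclusion process in \cite{FS}. Convergence of the specific entropy at positive times was proved for another model in \cite{Kos}.

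Section \ref{sec_model} introduces the lattice gas and its free energy. Section \ref{sec_prelim} provides the notions of currents and local profiles. The main result is Theorem \ref{theorem} in Section \ref{sec_result}, and it is proved in Section \ref{sec_proof}. The appendix contains the proof of the rigidity property and two auxiliary estimates.

\section{A Lattice Gas with Two Phases}\label{sec_model}

Let $d\ge2$, $\TT=(\RR/\ZZ)^d$ and $\TT_N=(\ZZ/N\ZZ)^d$. A configuration $\eta\in\{0,1\}^{\TT_N}$ is also viewed as a periodic function on $\ZZ^d$. We call the variables $\eta_x$ spins, and write $\eta^{xy}$ for the configuration with $\eta_x$ and $\eta_y$ exchanged.

\begin{definition}
A \textbf{Kac kernel} is a smooth even function $\phi:\RR^d\to[0,\infty)$ with $\int\phi=1$ and $\phi(y)=0$ for $|y|\ge1$.
\end{definition}

Fix a Kac kernel and a constant $\gamma>4$, which plays the role of the inverse temperature. For an integer $\ell<N/2$ put $\phi_\ell=\ell^{-d}\phi(\cdot/\ell)$ and
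\begin{equation}\label{ham}
H(\eta)=-\frac\gamma2\sum_{x\ne y}\phi_\ell(x-y)\eta_x\eta_y+\frac\gamma2\sum_x\eta_x,\qquad
h_x(\eta)=\gamma\sum_{y\ne x}\phi_\ell(x-y)\eta_y-\frac\gamma2 .
\end{equation}
Adding a particle at an empty site $x$ changes $H$ by $-h_x$. Let $\nu$ be the probability measure proportional to $e^{-H}$. The diffusively scaled Kawasaki dynamics $\eta(t)$ has the generator
\[
\mathcal L_Nf(\eta)=N^2\sum_b c_b(\eta)\big(f(\eta^b)-f(\eta)\big),\qquad
c_{xy}(\eta)=e^{-(H(\eta^{xy})-H(\eta))/2}.
\]
The sum runs over the bonds $b=(x,x+e)$, where $e$ is a coordinate unit vector. The process is reversible with respect to $\nu$. Its law at time $t$ is denoted by $\mu_t=f_t\nu$.

The mean--field energy function and the mobility are
\[
W(s)=s\log s+(1-s)\log(1-s)+\frac\gamma2s(1-s),\qquad \chi(s)=s(1-s).
\]
Since $\gamma>4$, the function $W$ has two minimizers $\rho_v<\frac12<\rho_l=1-\rho_v$, the vapour and the liquid density. We have $W'\le0$ on $[\frac12,\rho_l]$, $W''>0$ outside $(\rho_v,\rho_l)$, and $(s-\frac12)W'''(s)\ge0$. The convex envelope $\Phi$ of $W$ is constant on $[\rho_v,\rho_l]$ and equals $W$ elsewhere. Although $W'$ is not monotone, the \emph{generalized chemical potential}
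\begin{equation}\label{generalized}
W'(s)+h(s)=\log\frac{s}{1-s},\qquad h(s):=\gamma\Big(s-\frac12\Big),
\end{equation}
is increasing, with inverse $G(\lambda)=e^\lambda/(1+e^\lambda)$. It is the counterpart of the generalized pressure in \cite{RvW}.

The microscopic and the macroscopic free energy are
\[
\cF_N(\mu)=N^{-d}\sum_\eta\mu(\eta)\big(\log\mu(\eta)+H(\eta)\big),\qquad F(\rho)=\int_\TT\Phi(\rho)\,dy .
\]
Up to an additive constant, $N^d\cF_N(\mu)$ is the relative entropy $\Ent(\mu|\nu)$. Hence $\cF_N(\mu_t)$ is nonincreasing in $t$.

\section{Currents and Local Profiles}\label{sec_prelim}

\subsection{Notations}
From now on $\ell=\ell_N$ satisfies
\begin{equation}\label{scales}
\ell\to\infty,\qquad \ell/N\to0\qquad\text{as }N\to\infty,
\end{equation}
and $N$ is large. Constants $C,c>0$ depend on $d,\gamma,\phi$ and the final time $T$, and on further parameters only where we say so. We put $Q^k_x=x+\{0,\dots,k-1\}^d$.

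A function on $\TT_N$ is identified with a step function on $\TT$, and a function on the bonds with a vector field. In particular the empirical density is $\rho_N(t,y)=\eta_{\lfloor Ny\rfloor}(t)$. By $\cY$ and $\cX$ we denote the sets of measurable $[0,1]$--valued functions on $\TT$ and on $\RR^d$. Both carry the weak--$*$ topology, in which they are compact and metrizable.

We have $|h_x|\le\gamma$ and $|h_{x+e}-h_x|\le C/\ell$. Flipping the spin at $z$ changes $h_x$ by at most $C\ell^{-d}$, and not at all if $z=x$ or $|z-x|\ge\ell$. Consequently $C^{-1}\le c_{xy}\le C$ for all $x,y$, and $c_b=1+O(1/\ell)$ for bonds.

\subsection{Currents}
\begin{definition}
A function $g(\eta)$ is a \textbf{current} for the pair $(x,y)$ if $\nu(\eta^{xy})g(\eta^{xy})=-\nu(\eta)g(\eta)$ for all $\eta$. We call $|x-y|$ its \textbf{length}.
\end{definition}

A current remains a current when multiplied by a function that is invariant under the exchange. By \eqref{ham}, two examples are
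\[
w_{xy}=c_{xy}(\eta_x-\eta_y),\qquad v_{xy}=p_xq_y-p_yq_x,\qquad\text{where } p_x=\eta_xe^{-h_x},\quad q_x=1-\eta_x .
\]
For a probability density $f$ with respect to $\nu$ let $\EE_f$ be the expectation under $f\nu$, and
\[
D_{xy}(f)=\sum_\eta\nu(\eta)\Big(\sqrt{f(\eta^{xy})}-\sqrt{f(\eta)}\Big)^2,\qquad \cD(f)=\sum_bD_b(f).
\]
A current satisfies $\EE_fg=\frac12\sum_\eta\nu(\eta)g(\eta)(f(\eta)-f(\eta^{xy}))$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{ibp}
|\EE_fg|\le C\,D_{xy}(f)^{1/2}\,(\EE_fg^2)^{1/2}.
\end{equation}

For lattice boxes $A,B$ let $\bar p_A,\bar q_A$ be the averages of $p,q$ over $A$, and set
\[
\zeta(A)=\frac{\bar p_A}{\bar p_A+\bar q_A},\qquad
X_{A,B}=\bar p_A\bar q_B-\bar p_B\bar q_A=\frac1{|A||B|}\sum_{x\in A,\,y\in B}v_{xy}.
\]
The quantity $\zeta(A)$ measures the chemical potential in $A$. Since $p_x+q_x\ge e^{-\gamma}$,
\begin{equation}\label{zetaX}
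|\zeta(A)-\zeta(B)|\le C|X_{A,B}| .
\end{equation}
A spin flip changes $\bar p_A$ and $\bar q_A$ by at most $C/|A|$, and only if it occurs within distance $\ell$ of $A$.

\subsection{Local Profiles}
The local profile at $x$ is the element $U^x(y)=\eta_{x+\lfloor\ell y\rfloor}$ of $\cX$. For an integer $L$ let $\av{\cdot}$ be the average over $[0,L)^d$. Then $\rho^L_x:=\av{U^x}$ is the particle density in $Q_x^{L\ell}$.

For $U\in\cX$ put $h[U]=\gamma(\phi*U-\frac12)$, $p[U]=Ue^{-h[U]}$ and $q[U]=1-U$. For boxes $A,B\subset\RR^d$ define $\zeta(A)[U]$ and $X_{A,B}[U]$ by the formulas above. These are continuous functions on $\cX$, because the convolution is compact. Their values at $U^x$ differ from the lattice quantities for the boxes $x+\ell A$, $x+\ell B$ by $O(1/\ell)$. In the same way $h_{x+z}$ and $\ell(h_{x+z+e}-h_{x+z})$ differ from $h[U^x](z/\ell)$ and $\partial_eh[U^x](z/\ell)$ by $O(1/\ell)$.

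\begin{definition}
We call $U\in\cX$ an \textbf{equilibrium profile} if for some constant $\lambda\in[-\infty,\infty]$
\begin{equation}\label{equil}
U=G(\lambda+h[U])\qquad\text{in }\RR^d .
\end{equation}
\end{definition}

Equation \eqref{equil} says that $p[U]/(p[U]+q[U])$ is the constant $G(\lambda)$. So $U$ is an equilibrium profile if and only if $X_{A,B}[U]=0$ for all boxes. Let $\mathcal K\subset\cX$ be closed and free of equilibrium profiles. By compactness and $X_{A,B}=-X_{B,A}$ there are finitely many pairs of boxes and $\sigma'>0$ with
\begin{equation}\label{detect}
\max_iX_{A_i,B_i}[U]\ge2\sigma'\qquad\text{for all }U\in\mathcal K .
\end{equation}

The following rigidity property is proved in the appendix.

\begin{lemma}[Rigidity]\label{lemma_rigid}
For every $\delta\in(0,\rho_v)$ there is $L_0(\delta)\ge1/\delta$ with the following property. If $L\ge L_0(\delta)$ and $U$ is an equilibrium profile with $\av U\notin(\rho_v-\delta,\rho_l+\delta)$, then $U$ is constant.
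\end{lemma}

For the constant profile $s\in[0,1]$ and $\theta\in\RR$, the ratio $e^\theta p/(e^\theta p+q)$ equals
\begin{equation}\label{Gamma}
\Gamma_\theta(s)=\frac{se^{\theta-h(s)}}{se^{\theta-h(s)}+1-s},\qquad\text{with}\qquad
\Gamma_\theta'(s)=\frac{e^{\theta-h(s)}\,(1-\gamma\chi(s))}{(se^{\theta-h(s)}+1-s)^2}.
\end{equation}
As $1-\gamma\chi=\chi W''$, we have $\Gamma_0'\ge c$ on $[0,\rho_v]\cup[\rho_l,1]$.

\section{The Main Result}\label{sec_result}

Let $\Theta$ be the continuous function on $[0,1]$ that vanishes on $[\rho_v,\rho_l]$ and satisfies $\Theta'=1-\gamma\chi$ elsewhere. The limit density will solve
\begin{equation}\label{stefan}
\partial_t\rho=\Delta\Theta(\rho)\quad\text{in }(0,T)\times\TT,\qquad\rho(0)=\rho_0 .
\end{equation}
This is the weak form of the two--phase Stefan problem. The density diffuses in each phase and takes the values $\rho_v$, $\rho_l$ on the two sides of an interface, whose speed is given by conservation of mass.

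\begin{definition}[Weak solution to \eqref{stefan}]
A function $\rho\in C([0,T];\cY)$ with $\rho(0)=\rho_0$ is a \textbf{weak solution} if $\Theta(\rho)\in L^2(0,T;H^1(\TT))$ and the equation holds in the sense of distributions.
\end{definition}

Weak solutions are unique, since two of them satisfy
\[
\frac{d}{dt}\norm{\rho_1-\rho_2}_{\dot H^{-1}}^2=-2\int_\TT(\Theta(\rho_1)-\Theta(\rho_2))(\rho_1-\rho_2)\,dy\le0 .
\]

\begin{theorem}\label{theorem}
Let $d\ge2$, $\gamma>4$, $T>0$, and let $\ell=\ell_N$ satisfy \eqref{scales}. Suppose that $\rho_N(0)$ converges in probability to a deterministic $\rho_0\in\cY$. Assume one of the following conditions.
\begin{enumerate}
\item[(a)] The initial laws are well prepared, that is, $\limsup_{N\to\infty}\cF_N(\mu_0)\le F(\rho_0)$.
\item[(b)] $\ell^d/\log N\to0$.
\end{enumerate}
Then \eqref{stefan} has a unique weak solution $\rho$, and for every $\psi\in C(\TT)$
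\[
\sup_{0\le t\le T}\Big|\int_\TT\big(\rho_N(t)-\rho(t)\big)\psi\,dy\Big|\to0\qquad\text{in probability.}
\]
\end{theorem}

\begin{remark}
For product measures with profile $\rho_0$ one has $\cF_N(\mu_0)\to\int W(\rho_0)$. They satisfy (a) if $\rho_0\notin(\rho_v,\rho_l)$ a.e., with no regularity required of the interface. Every $\rho_0\in\cY$ is a weak--$*$ limit of such profiles with the same value of $F$, and therefore admits well--prepared laws.
\end{remark}

\begin{remark}
The theorem holds along any sequence $N\to\infty$. By a diagonal argument, case (b) therefore covers the iterated limit in which first $N\to\infty$ and then $\ell\to\infty$. For rapidly growing ranges some preparation is expected to be necessary, in view of the metastable evolutions in \cite{LOP,Gia,Yau}. We do not treat ill--prepared data outside (b), nor do we identify the exact limit for fixed $\ell$.
\end{remark}

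\section{Proof of Theorem \ref{theorem}}\label{sec_proof}
Conditions (a) and (b) are not used before Section \ref{sec_limit}.

\subsection{A Priori Estimates}
Since $\nu(\eta)\ge e^{-CN^d}$, we have $\Ent(\mu_0|\nu)\le CN^d$. The Dirichlet form of $\mathcal L_N$ at $\sqrt f$ is at least $\frac14N^2\cD(f)$. The entropy production inequality \cite[Appendix 1]{KL} thus gives
\begin{equation}\label{dirichlet}
\int_0^T\cD(f_t)\,dt\le CN^{d-2}.
\end{equation}
Let $\bar f$ be the average of $f_t$ over $t\in[0,T]$ and over all translations. We write $\bP$, $\bE$ for probability and expectation under $\bar f\nu$. Convexity of $\cD$ and Lemma \ref{lemma_moving} yield
\begin{equation}\label{Dxy}
D_{xy}(\bar f)\le C|x-y|^2N^{-2}.
\end{equation}

\begin{lemma}[Concentration of currents]\label{lemma_conc}
Let $X=\sum_ig_i$, where $g_i$ is a current of length $n_i$, $\sum_i\norm{g_i}_\infty\le C_0$ and $\sum_in_i\norm{g_i}_\infty\le C_0k$. Suppose that exchanging any two spins changes $X$ by at most $\iota\in(0,1]$. Then for $\sigma\in(0,1)$
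\[
\bE X^2\le C\big(k^2N^{-2}+\iota\big),\qquad
\bP(X\ge\sigma)\le C_\sigma\big(k^2N^{-2}+e^{-c_\sigma/\iota}\big),
\]
with constants that also depend on $C_0$.
\end{lemma}

\begin{proof}
Let $Y$ be any function, and $Y^i$ its value after the exchange belonging to $g_i$. Then $g_i(Y+Y^i)$ is a current. By \eqref{ibp} and \eqref{Dxy},
\[
\bE[XY]\le C\frac kN\max_i\big(\bE(Y+Y^i)^2\big)^{1/2}+C\max_i\bE|Y-Y^i| .
\]
The choice $Y=X$ gives the first estimate. For the second take $Y=\exp(-a(\sigma-X)_+/\iota)$ with $a\in(0,1]$. Then $Y\le1$, $e^{-a}\le Y^i/Y\le e^a$ and $XY\ge\frac\sigma2Y-Ce^{-a\sigma/(2\iota)}$. Hence
\[
\frac\sigma2\,\bE Y\le C\frac kN(\bE Y)^{1/2}+Ca\,\bE Y+Ce^{-a\sigma/(2\iota)} .
\]
Choose $a$ with $Ca\le\sigma/4$ and use $\bP(X\ge\sigma)\le\bE Y$.
\end{proof}

The lemma applies to $X_{A,B}$ with $k=\operatorname{diam}(A\cup B)$ and $\iota=C/\min(|A|,|B|)$. Together with \eqref{detect} it shows that
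\begin{equation}\label{localeq}
\bE|\Lambda(U^0)|\to0\qquad\text{for every }\Lambda\in C(\cX)\text{ that vanishes on all equilibrium profiles.}
\end{equation}

We turn to estimates on trajectories. Let $\PP$ be the law of the process and $\PP'$ another law. If $\EE'e^{N^dY_k}\le1$ for $k=1,\dots,K$, the entropy inequality gives
\begin{equation}\label{entineq}
\EE\max_kY_k\le N^{-d}\big(\Ent(\PP|\PP')+\log K\big).
\end{equation}
Suppose that bounded functions $V^k_t(\eta)$ satisfy $\EE_fV_t^k\le\frac14N^2\cD(f)$ for all $t$ and all densities $f$. By the Feynman--Kac bound \cite[Appendix 1, Lemma 7.2]{KL}, the variable $\exp\int_0^TV_t^k(\eta(t))\,dt$ then has mean at most one under the stationary process. Therefore
\begin{equation}\label{FK}
\EE\max_kN^{-d}\int_0^TV^k_t(\eta(t))\,dt\le C+N^{-d}\log K .
\end{equation}

For a bounded function $\omega_b(t)$ on the bonds put
\[
J_N(\omega)=N^{1-d}\int_0^T\sum_b\omega_b(t)\,w_b(\eta(t))\,dt .
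\]
Let $\hat J_N(\omega)$ be the sum of $\pm N^{-d-1}\omega_b(t)$ over all particle jumps. Here $t$ is the time of the jump, $b$ is its bond, and the sign gives its direction. Then $\hat J_N(\omega)-J_N(\omega)$ is the final value of a martingale, with variance at most $CN^{-d}\norm\omega_{L^2}^2$. By \eqref{ibp} we may use $V=N\sum_b\omega_bw_b-C\sum_b\omega_b^2$ in \eqref{FK}. For $K\le N^5$ we obtain
\begin{equation}\label{fluxbound}
\EE\max_{k\le K}\big(J_N(\omega^k)-C\norm{\omega^k}_{L^2}^2\big)\le C,\qquad
\EE\max_{k\le K}|J_N(\omega^k)|\le C\max_{k\le K}\norm{\omega^k}_{L^2},
\end{equation}
where the second bound follows by scaling.

\begin{corollary}\label{cor_limits}
Along a subsequence, and on a suitable common probability space, there are random functions $\rho\in C([0,T];\cY)$ and $J\in L^2((0,T)\times\TT)^d$ such that the following holds.
\begin{enumerate}
\item $\rho_N(t)\to\rho(t)$ in $\cY$ uniformly in $t$, almost surely.
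\item $J_N(\omega_N)$ and $\hat J_N(\omega_N)$ converge in probability to $\iint J\cdot\omega$ whenever the deterministic fields $\omega_N$ converge to $\omega$ in $L^2$.
\item $\partial_t\rho+\dv J=0$ and $\rho(0)=\rho_0$.
\item $\cF_N(\mu_t)$ converges to a limit $\cF(t)$ for every $t\in[0,T]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\psi$ be smooth, and $\nabla_N\psi$ the discrete gradient of its cell averages. Then
\[
\int_\TT(\rho_N(t)-\rho_N(s))\psi\,dy=\hat J_N(1_{(s,t]}\nabla_N\psi).
\]
Apply \eqref{fluxbound} to all $s,t\in N^{-2}\ZZ$ with $|t-s|\le\tau$. A time interval of length $N^{-2}$ contributes $O(1/N)$ to $J_N$, and the martingale is uniformly small by Doob's inequality. So the expected modulus of continuity of $\int\rho_N\psi$ at scale $\tau$ is at most $C_\psi\sqrt\tau+o(1)$. Hence $\rho_N$ is tight, with continuous limits.

The variables $J_N(\omega)$ are tight for $\omega$ in a countable dense $\mathbb Q$--linear space of smooth fields. We pass to a subsequence and use Skorokhod's representation. By the first bound in \eqref{fluxbound} the limit is almost surely a bounded functional on $L^2$, which defines $J$. The second bound gives assertion 2, and assertion 3 follows. Assertion 4 is Helly's theorem.
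\end{proof}

In the same construction we may require that countably many uniformly bounded functions of the process converge almost surely weakly--$*$ in $L^\infty((0,T)\times\TT)$. We do so for the fields introduced in Section \ref{sec_flux}.

\begin{lemma}[Energy inequality]\label{lemma_energy}
For $0\le s\le t\le T$, and with the convention $0/0=0$,
\[
\EE F(\rho(t))\le\cF(t),\qquad \EE\int_s^t\!\!\int_\TT\frac{|J|^2}{\chi(\rho)}\le\cF(s)-\cF(t).
\]
\end{lemma}

\begin{proof}
Let $W^*$ be the Legendre transform of $W$ and let $\psi_1,\dots,\psi_K\in C(\TT)$. The entropy inequality and Lemma \ref{lemma_partition}(i) give
\[
\cF(t)\ge\EE\max_k\int_\TT\big(\psi_k\rho(t)-W^*(\psi_k)\big)\,dy .
\]
Letting the $\psi_k$ exhaust a dense sequence proves the first assertion.

For the second we work on $[s,t]$. Let $\omega$ be a smooth vector field and $\omega_b=\omega(\cdot,x/N)\cdot e$ for $b=(x,x+e)$. Under any initial law the exponential martingale
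\[
\exp\Big(N^d\hat J_N(\omega)-N^2\int_s^t\sum_{b=(x,y)}c_b\big(e^{\omega_b(\eta_x-\eta_y)/N}-1\big)\Big)
\]
has mean one. Its exponent is $N^d(\hat J_N(\omega)-J_N(\omega)-B_N(\omega)+o(1))$ uniformly in the path, where
\[
B_N(\omega)=N^{-d}\int_s^t\sum_{b=(x,y)}\tfrac12\,\omega_b^2(\eta_x-\eta_y)^2 .
\]
Let $\hat\PP$ be the law of the time--reversed path, and $\PP'$ the law of the process started at time $s$ from $\mu_t$. By reversibility their densities with respect to the stationary process are $f_s(\eta(t))$ and $f_t(\eta(s))$. Thus
\[
\Ent(\hat\PP|\PP')=N^d\big(\cF_N(\mu_s)-\cF_N(\mu_t)\big).
\]
Reversing time in the path and in $\omega$ changes the sign of $\hat J_N$, and leaves $J_N$ and $B_N$ unchanged. Now \eqref{entineq}, applied to $\hat\PP$ and $\PP'$, gives for fixed $\omega^1=0,\omega^2,\dots,\omega^K$
\begin{equation}\label{reverse}
\EE\max_k\big(-\hat J_N(\omega^k)-J_N(\omega^k)-B_N(\omega^k)\big)\le\cF_N(\mu_s)-\cF_N(\mu_t)+o(1).
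\end{equation}

If $g$ depends on finitely many spins, then $c_b(g(\eta^b)-g(\eta))$ is a current. By \eqref{ibp}, \eqref{Dxy} and $c_b\to1$, every weak limit of $\bP$ on $\{0,1\}^{\ZZ^d}$ is exchangeable, and hence a mixture of Bernoulli measures. By the law of large numbers we may replace $\frac12(\eta_x-\eta_y)^2$ in $B_N$ by the value of $\chi$ at the density in $Q_x^k$. The error vanishes in $L^1(\PP)$ as $N\to\infty$ and then $k\to\infty$. Since $\chi$ is concave, it follows that $(B_N(\omega)-\iint\chi(\rho)|\omega|^2)_+\to0$ in probability. Fatou's lemma turns \eqref{reverse} into
\[
\EE\max_k\int_s^t\!\!\int_\TT\big(-2J\cdot\omega^k-\chi(\rho)|\omega^k|^2\big)\le\cF(s)-\cF(t).
\]
We conclude by letting the $\omega^k$ exhaust a dense sequence in $L^2$.
\end{proof}

\subsection{Strong Convergence}
The density may oscillate inside the coexistence interval. We show that it does not oscillate outside. We give the arguments for the liquid, those for the vapour being the same. Fix $\delta\in(0,\rho_v/2)$ and $L\ge L_0(\delta)$, and put
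\[
\Psi(s)=(s-\rho_l-2\delta)_+ .
\]

\begin{lemma}[Two--point estimate]\label{lemma_twopoint}
For $0<\tau<1/4$, with $C$ independent of $\delta$ and $L$,
\[
\limsup_{N\to\infty}\ \max_{z\in\ell\ZZ^d,\ |z|_\infty\le\tau N}\ \bE\big|\Psi(\rho^L_z)-\Psi(\rho^L_0)\big|^2\le C\tau^2 .
\]
\end{lemma}

\begin{proof}
By translation invariance it suffices to take $z=i_1\ell e$ with $0<i_1\le\tau N/\ell$. Fix $\sigma\in(0,1)$. In Steps 1 and 2 constants may depend on $\delta,L,\sigma$. We use the scales
\[
n=\lceil(\log N)/\ell\rceil,\qquad k_1=n\ell,\qquad k_2=\max(k_1,\lceil\sqrt N\rceil).
\]
Either $n=1$ and $k_1=\ell$, or $k_1\le2\log N$. In both cases $n=o(\log N)$ and $k_1\ge\log N$.

\emph{Step 1: bad clusters are small.} Choose a coordinate vector $e'\ne e$, and call the points of the planar lattice $\ell\ZZ e+\ell\ZZ e'$ nodes. For a node $y$ let $\hat Q_y$ be the cube $Q_x^{k_1}$, $x\in k_1\ZZ^d$, that contains it. We call $y$ good if
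\begin{equation}\label{good}
|\zeta(Q^\ell_y)-\zeta(\hat Q_y)|\le\sigma,\qquad\text{and}\qquad
|\zeta(Q^\ell_y)-\Gamma_0(\rho_y^L)|\le\sigma\ \text{ in case }\rho_y^L\ge\rho_l+\delta .
\end{equation}
Otherwise $y$ is bad. By Lemma \ref{lemma_rigid} the closed set
\[
\mathcal K=\big\{U:\ \av U\ge\rho_l+\delta,\ \ |\zeta([0,1)^d)[U]-\Gamma_0(\av U)|\ge\sigma/2\big\}
\]
contains no equilibrium profile. By \eqref{zetaX} and \eqref{detect} there is $\sigma'>0$ such that at every bad node one of the observables
\[
X_{y+\ell A_i,\,y+\ell B_i},\qquad \pm X_{Q_y^\ell,\hat Q_y}
\]
is at least $\sigma'$. Their number $M$ is independent of $N$.

Call two nodes $*$--adjacent if they are nearest or diagonal neighbours. A bad cluster is a maximal $*$--connected set of bad nodes. Consider a $*$--connected set of $j\le n$ nodes. If all of them are bad, then one of $M^j$ averages of $j$ observables, one for each node, is at least $\sigma'$. Such an average consists of currents of length at most $Ck_1$. A given spin influences the boxes of size $O(\ell)$ at a bounded number of nodes only. So an exchange alters the average by at most
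\[
\frac{C}{j\ell^d}+\frac{C}{k_1^d}\le\frac C{j\ell^d}.
\]
At most $C^j$ such sets contain a given node. By Lemma \ref{lemma_conc}, the probability that a given node lies in a bad cluster with at least $j$ nodes is bounded by
\[
\pi_j=C^j\big(k_1^2N^{-2}+e^{-cj\ell^d}\big),\qquad 1\le j\le n .
\]
We claim that
\begin{equation}\label{peierls}
\frac N\ell\,\pi_n+\sum_{j\le n}\pi_j\to0 .
\end{equation}
The terms containing $k_1^2N^{-2}$ add up to $O(\ell/N)$ if $n=1$, and to at most $N^{-1+o(1)}$ otherwise. For the other terms use $Ce^{-c\ell^d}\to0$ and $n\ell^d\ge\ell\log N$.

\emph{Step 2: a path of good nodes.} By \eqref{peierls}, outside an event of probability $o(1)$ no node $i\ell e$, $0\le i\le i_1$, lies in a bad cluster with $\min(n,i+1,i_1-i+1)$ or more nodes. Then $0$ and $z$ are good. Every bad cluster that meets the segment $[0,z]$ has fewer than $n$ nodes, and lies strictly between $0$ and $z$ in the direction $e$.

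We use the following fact \cite[Lemma 2.23]{Kes}. For a finite $*$--connected set, the nodes outside it that are $*$--adjacent to it and joined to infinity by a nearest neighbour path in its complement form a nearest neighbour connected set. For a bad cluster this exterior boundary consists of good nodes. Now walk along the segment from $0$. Whenever the next node is bad, follow the exterior boundary of its cluster to the node after the last visit of the segment to that cluster. This gives a nearest neighbour path of good nodes from $0$ to $z$ within distance $Ck_1$ of the segment.

\emph{Step 3: the chemical potential along the path.} Put $\zeta_i=\zeta(Q^{k_2}_{ik_2e})$ for $0\le i\le\lceil\tau N/k_2\rceil$, and $\cO=\sum_i|\zeta_{i+1}-\zeta_i|$. Since $d\ge2$ we have $k_2^{-d}\le k_2^2N^{-2}$. Thus \eqref{zetaX} and Lemma \ref{lemma_conc} give $\bE|\zeta_{i+1}-\zeta_i|^2\le Ck_2^2N^{-2}$, and
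\begin{equation}\label{osc}
\bE\,\cO^2\le C(\tau+k_2/N)^2 .
\end{equation}
The nodes within distance $Ck_1$ of the segment belong to $O(N/k_1)$ cubes $\hat Q_y$. We compare each $\zeta(\hat Q_y)$ with the $\zeta_i$ of a nearest cube. The probability that one of the differences exceeds $\sigma$ is at most
\[
C_\sigma\frac N{k_1}\big(k_2^2N^{-2}+e^{-c_\sigma k_1^d}\big)\to0 .
\]

\emph{Step 4: conclusion.} Outside the exceptional events, \eqref{good} gives $|\Gamma_0(\rho^L_y)-\zeta_0|\le\cO+3\sigma$ at every node of the path with $\rho_y^L\ge\rho_l+\delta$. As $\Gamma_0'\ge c$ on $[\rho_l,1]$, the values of $\rho^L$ at two such nodes differ by at most $C(\cO+\sigma)$, with $C$ independent of $\delta,L,\sigma$. If all nodes of the path are of this kind, then
\begin{equation}\label{pathbound}
|\Psi(\rho_z^L)-\Psi(\rho_0^L)|\le C(\cO+\sigma).
\end{equation}
Otherwise recall that $\rho^L$ changes by at most $1/L\le\delta$ in one step. If $\Psi(\rho^L)$ is positive at an end point, the path then contains a node with $\rho_l+\delta\le\rho^L_y\le\rho_l+2\delta$. So $\Psi(\rho^L)\le C(\cO+\sigma)$ at both end points, and \eqref{pathbound} holds again. We use \eqref{osc}, let $N\to\infty$, and then let $\sigma\to0$.
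\end{proof}

\begin{lemma}\label{lemma_strong}
We have $\Psi(\rho^L)\to\Psi(\rho)$ in $L^2(\PP\otimes dt\otimes dy)$. The functions $(\rho-\rho_l)_+$ and $(\rho_v-\rho)_+$ belong to $L^2(\PP\otimes dt;H^1(\TT))$, and hence so does $\Theta(\rho)$.
\end{lemma}

\begin{proof}
Consider finitely many numbers $s_z\in[0,1]$ with mean $\bar s$. Let $a$ and $\varsigma$ be the mean and the variance of the numbers $\Psi(s_z)$. If $a>0$, the fraction of indices with $\Psi(s_z)=0$ is at most $\varsigma/a^2$. Therefore
\[
0\le a-\Psi(\bar s)\le\min(a,\varsigma/a^2)\le\varsigma^{1/3},
\]
and the final bound also holds for $a=0$. We apply this to $s_z=\rho^L_{x+z}$, $z\in\ell\ZZ^d\cap[0,\tau N)^d$, and call their mean $\rho_x^{L,\tau}$. Lemma \ref{lemma_twopoint} gives
\[
\limsup_{N\to\infty}\bE|\Psi(\rho_0^L)-\Psi(\rho_0^{L,\tau})|\le C\tau^{2/3}.
\]
By Corollary \ref{cor_limits}, $\rho^{L,\tau}$ converges to the average of $\rho(t)$ over $y+[0,\tau)^d$. Letting $\tau\to0$ proves the convergence in $L^1$, and so in $L^2$.

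Lemma \ref{lemma_twopoint} now yields $\EE\iint|\Psi(\rho(t,y+\tau e))-\Psi(\rho(t,y))|^2\le C\tau^2$. We let $\delta\to0$ and obtain the second assertion.
\end{proof}

\subsection{The Flux in the Pure Phases}\label{sec_flux}
The current $w_b$ differs from a gradient by $O(1/\ell)$, and this error is multiplied by $N$ in $J_N$. We therefore need an observable whose increments are sums of exact currents.

Fix a coordinate vector $e$ and a rational $\theta\in[-\gamma,\gamma]$. Put
\[
\alpha_y=\min(1,e^{h_y-\theta}),\qquad p'_y=\alpha_ye^\theta p_y,\qquad q'_y=\alpha_yq_y,\qquad r_y=1-p'_y-q'_y .
\]
Then $0\le r_y\le\min(\beta,|h_y-\theta|)$ with $\beta=1-e^{-2\gamma}$. With $x_j=x+j\ell e$ and $m=\lfloor N/(2\ell)\rfloor-1$ define
\[
u_x=\sum_{j=0}^mp'_{x_j}\prod_{i<j}r_{x_i}\in[0,1],\qquad
\kappa_x=\frac1\ell+\max_{y\in[x,x_1]}\big(|h_y-\theta|+\ell\,|h_{y+e}-h_y|\big)\le C .
\]
One may think of inspecting the spins at $x_0,x_1,\dots$ in turn and rejecting each with probability $r_{x_j}$. Then $u_x$ is the probability that the first accepted spin is a particle. Note that the fields $h_{x_j}$ do not depend on any of the spins $\eta_{x_i}$.

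\begin{lemma}[Decomposition of the current]\label{lemma_decomp}
We have
\[
\sum_{b\subset[x,x_1]}w_b=u_x-u_{x_1}+\sum_jg_{x,j}+O(\beta^m),
\]
where $g_{x,j}$ is the translate by $x$ of a current of length $n_j$, and $|g_{x,j}|\le a_j\kappa_x$ with constants $a_j$ such that $\sum_ja_jn_j\le C\ell$.
\end{lemma}

\begin{proof}
Let $u'=\sum_{j=1}^mp'_{x_j}\prod_{1\le i<j}r_{x_i}$. Then $u'=u_{x_1}+O(\beta^m)$, and the same sum with $q'$ in place of $p'$ equals $1-u'+O(\beta^m)$. From $u_x=p'_x+r_xu'$ we get $u_x-u'=p'_x(1-u')-q'_xu'$, that is,
\[
u_x-u_{x_1}=\sum_{j=1}^m\Big(e^\theta\alpha_x\alpha_{x_j}\prod_{1\le i<j}r_{x_i}\Big)v_{xx_j}+O(\beta^m).
\]
The bracket does not depend on $\eta_x$ or $\eta_{x_j}$, so the $j$th term is a current of length $j\ell$. For $j\ge2$ it is bounded by $\beta^{j-2}\kappa_x$. The first term and $w_{xx_1}$ both have the form $(\eta_x-\eta_{x_1})(1+O(\kappa_x))$. Their difference is a current of length $\ell$ and size $O(\kappa_x)$.

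It remains to compare $w_{xx_1}$ with the sum over the bonds. With $y=x+ie$ and $z=y+e$,
\[
w_{xx_1}-\sum_{b\subset[x,x_1]}w_b=\sum_{i=1}^{\ell-1}\big(w_{xz}-w_{xy}-w_{yz}\big).
\]
Fix the spins outside $\{x,y,z\}$ and the number of particles on these three sites. Unless this number is one or two, the summand vanishes. Otherwise there are three configurations, which we label by the position of the single particle or the single hole. Let $1_x,1_y,1_z$ be their indicator functions and $\nu_x,\nu_y,\nu_z$ their probabilities. Then $\nu w_{xy}=\pm\sqrt{\nu_x\nu_y}\,(1_x-1_y)$, and likewise for the other two pairs with the same sign. Hence
\[
w_{xz}-w_{xy}-w_{yz}=\Big(\sqrt{\nu_z/\nu_y}-1\Big)w_{xy}+\Big(\sqrt{\nu_x/\nu_y}-1\Big)w_{yz}.
\]
The coefficients are invariant under exchanges among the three sites, so both terms are currents. Moreover $|\log(\nu_z/\nu_y)|\le|h_z-h_y|+C\ell^{-d}\le C\kappa_x/\ell$ and $|\log(\nu_x/\nu_y)|\le C\kappa_x$. The first current has length at most $\ell$ and the second has length one. Summing over $i$ completes the proof.
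\end{proof}

Let $S=\{(t,y):\rho(t,y)\notin[\rho_v,\rho_l]\}$ be the random set occupied by the pure phases.

\begin{lemma}\label{lemma_flux}
Almost surely $J=-\nabla\Theta(\rho)$ a.e.\ on $S$.
\end{lemma}

\begin{proof}
Let $u^\theta$ and $K^\theta$ be the weak--$*$ limits of $u$ and $\kappa^2$.

\emph{Step 1: an identity for $J$.} Let $\psi(t,y)$ be smooth and $\psi_x=\psi(t,x/N)$. By \eqref{ibp} and Lemmas \ref{lemma_decomp} and \ref{lemma_moving}, every density $f$ satisfies
\begin{align*}
\frac N\ell\sum_{x,j}\psi_x\EE_fg_{x,j}
&\le C\frac N\ell\sum_ja_jn_j\,\cD(f)^{1/2}\Big(\sum_x\psi_x^2\EE_f\kappa_x^2\Big)^{1/2}\\
&\le\frac{N^2}4\cD(f)+C_1\sum_x\psi_x^2\EE_f\kappa_x^2 .
\end{align*}
So \eqref{FK} applies to $V=\frac N\ell\sum_{x,j}\psi_xg_{x,j}-C_1\sum_x\psi_x^2\kappa_x^2$. We insert the identity of Lemma \ref{lemma_decomp}. The bond currents give $J_N(\omega_N)$ with $\omega_N\to\psi e$ uniformly. The terms with $u$ are summed by parts, and $(N/\ell)\beta^m\to0$. Using finite families of test functions that contain zero, and then Fatou's lemma, we find
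\[
\EE\sup_\psi\iint\big(\psi\,J\cdot e-u^\theta\partial_e\psi-C_1K^\theta\psi^2\big)\le C .
\]
By the Riesz representation theorem $\partial_eu^\theta\in L^2$ and
\begin{equation}\label{fluxid}
J\cdot e+\partial_eu^\theta=\sqrt{K^\theta}\;\Xi^\theta,\qquad\EE\norm{\Xi^\theta}_{L^2}^2\le C,
\end{equation}
with $C$ independent of $\theta$.

\emph{Step 2: the limits on $S$.} We show that
\begin{equation}\label{onS}
K^\theta=|h(\rho)-\theta|^2,\qquad u^\theta=\Gamma_\theta(\rho)\qquad\text{a.e. on }S.
\end{equation}
Up to $O(1/\ell)$, the variable $\kappa_0$ is a continuous function of $U^0$, with the value $|h(s)-\theta|$ at a constant profile $s$. Lemma \ref{lemma_rigid} and \eqref{localeq} give
\[
\bE\Big[\Psi(\rho_0^L)\,\big|\kappa_0^2-|h(\rho^L_0)-\theta|^2\big|\Big]\to0 .
\]

Next let $A=Q_0^\ell$ and $B=Q^\ell_{2\ell e'}$ with $e'\ne e$. Let $\bar u_A$ be the average of $u$ over $A$. Then
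\[
X:=\frac1{|A||B|}\sum_{x\in A,\,y\in B}\ \sum_{j=0}^m\Big(e^\theta\alpha_{x_j}\prod_{i<j}r_{x_i}\Big)v_{x_jy}
=\bar u_A\,\bar q_B-(1-\bar u_A)e^\theta\bar p_B+O(\beta^m).
\]
Each term is a current, because $B$ has distance more than $\ell$ from all $x_i$. A given site is of the form $x_j$ for at most one $x\in A$. For each $x$ it influences at most two of the fields $h_{x_j}$. So an exchange alters $X$ by at most $C\ell^{-d}$. Lemma \ref{lemma_conc} with $k=\ell$ shows $\bE X^2\to0$. Hence $\bar u_A-e^\theta\bar p_B/(e^\theta\bar p_B+\bar q_B)\to0$ in probability. Lemma \ref{lemma_rigid} and \eqref{localeq} now give
\[
\bE\Big[\Psi(\rho_0^L)\,\big|\bar u_A-\Gamma_\theta(\rho_0^L)\big|\Big]\to0 .
\]

Averaging over cubes of side $\ell$ does not change weak limits, and $\Psi(\rho^L)$ converges strongly by Lemma \ref{lemma_strong}. Thus \eqref{onS} holds where $\Psi(\rho)>0$. We let $\delta\to0$ and repeat the argument for the vapour.

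\emph{Step 3: conclusion.} Write $\partial_e\rho$ for the derivative of $(\rho-\rho_l)_+-(\rho_v-\rho)_+$. Weak derivatives in $L^2$ agree a.e.\ on a set where the functions agree. So \eqref{onS} gives $\partial_eu^\theta=\Gamma_\theta'(\rho)\partial_e\rho$ a.e.\ on $S$. By \eqref{Gamma} we have $|\Gamma_\theta'(\rho)-\Theta'(\rho)|\le C|h(\rho)-\theta|$ there. With \eqref{fluxid},
\[
|J\cdot e+\partial_e\Theta(\rho)|\le C|h(\rho)-\theta|\,\big(|\Xi^\theta|+|\partial_e\rho|\big)\qquad\text{a.e. on }S .
\]
For an integer $M$ use at each point a multiple $\theta$ of $1/M$ that is nearest to $h(\rho)$. Only $O(M)$ values occur, so
\[
\EE\iint_S|J\cdot e+\partial_e\Theta(\rho)|^2\le CM\cdot M^{-2}.
\]
We let $M\to\infty$.
\end{proof}

\subsection{The Limit Equation}\label{sec_limit}
It remains to show that there is no flux outside $S$. In case (a) we have $\cF(0)=F(\rho_0)$ by Lemma \ref{lemma_energy}. In case (b) the dynamics produces well--prepared laws at positive times.

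\begin{lemma}\label{lemma_relax}
Under condition (b) we have $\cF(t)=\EE F(\rho(t))$ for almost every $t$.
\end{lemma}

\begin{proof}
Cover all but $o(N^d)$ sites by disjoint cubes $B$ of side $L\ell$. Let $H_B$ be given by \eqref{ham} with the sums restricted to $B$. Let $n_B$ be the particle number in $B$, and $Z_B(n)$ the sum of $e^{-H_B}$ over the configurations in $B$ with $n$ particles. Then $H=\sum_BH_B+O(N^d/L)+o(N^d)$.

For a law $\mu=f\nu$ let $\mu_B$ and $\nu_B$ be the conditional laws of the spins in $B$, given $n_B$ and the spins outside $B$. We have $-\log\nu_B=H_B+\log Z_B(n_B)+O(|B|/L)$. By the chain rule, and since conditioning reduces Shannon entropy,
\[
-\sum_\eta\mu\log\mu\ \ge\ -\sum_B\EE_f\log\mu_B=-\sum_B\EE_f\big[\log\nu_B+\Ent(\mu_B|\nu_B)\big].
\]
Together with Lemma \ref{lemma_partition}(ii) this gives
\begin{equation}\label{upperF}
\cF_N(\mu)\le N^{-d}\sum_B\EE_f\Big[|B|\,\Phi\Big(\frac{n_B}{|B|}\Big)+\Ent(\mu_B|\nu_B)\Big]+\frac CL+o(1).
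\end{equation}
The measure $\nu_B$ lives on at most $2^{|B|}$ configurations. Each has probability at least $e^{-C|B|}$, and they are connected by exchanges across bonds in $B$. The density $g=\mu_B/\nu_B$ satisfies
\[
\Ent(\mu_B|\nu_B)\le\operatorname{Var}_{\nu_B}(g)\le e^{C|B|}\big(\max\sqrt g-\min\sqrt g\big)^2 .
\]
Joining a maximum and a minimum point of $g$ by a path of exchanges, we get
\[
\EE_f\Ent(\mu_B|\nu_B)\le e^{C|B|}\sum_{b\subset B}D_b(f).
\]
We insert $\mu=\mu_t$ in \eqref{upperF}, integrate in time, and average over translations of the cubes. By \eqref{dirichlet},
\[
\int_0^T\cF_N(\mu_t)\,dt\le T\,\bE\,\Phi(\rho_0^L)+Ce^{CL^d\ell^d}N^{-2}+\frac CL+o(1).
\]
The second term tends to zero by (b). Up to an error that vanishes uniformly as $\delta\to0$, the function $\Phi$ is a continuous function of $\Psi$ and its vapour counterpart. We use Lemma \ref{lemma_strong} and let $N\to\infty$, $L\to\infty$ and $\delta\to0$, in this order. We obtain $\int_0^T\cF(t)\,dt\le\int_0^T\EE F(\rho(t))\,dt$. The first inequality of Lemma \ref{lemma_energy} completes the proof.
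\end{proof}

Now fix $s\in[0,T)$ with $\cF(s)=\EE F(\rho(s))$. By Lemma \ref{lemma_energy}, for $t>s$,
\begin{equation}\label{EDI}
\EE F(\rho(t))+\EE\int_s^t\!\!\int_\TT\frac{|J|^2}{\chi(\rho)}\le\EE F(\rho(s)).
\end{equation}
We compare this with a chain rule, proved as in \cite{AL}. Let $\Phi_M$ be the convex function that agrees with $\Phi$ on $[\rho_v,\rho_l]$ and whose derivative is $\Phi'$ truncated at $\pm M$. Put $F_M(t)=\int_\TT\Phi_M(\rho(t))$. By Lemma \ref{lemma_strong} we have $\Phi_M'(\rho)\in L^2(0,T;H^1)$ almost surely. Convexity and the continuity equation give, for a.e.\ $t'$,
\[
F_M(t'+\tau)-F_M(t')\ge\int_{t'}^{t'+\tau}\!\!\int_\TT J(t'')\cdot\nabla\Phi_M'(\rho(t'))\,dy\,dt'' .
\]
We integrate over $t'\in(s,t)$, divide by $\tau$ and let $\tau\to0$. Since $F_M$ is lower semicontinuous at $s$, every Lebesgue point $t$ of $F_M$ satisfies
\[
F_M(t)\ge F_M(s)+\int_s^t\!\!\int_\TT J\cdot\nabla\Phi_M'(\rho).
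\]
By Lemma \ref{lemma_flux} and $\Theta'=\chi\Phi''$, the integrand equals $-|J|^2/\chi(\rho)$ on $S\cap\{|\Phi'(\rho)|<M\}$. It vanishes a.e.\ elsewhere. Letting $M\to\infty$ and taking expectations, we get for a.e.\ $t$
\[
\EE F(\rho(t))+\EE\int_s^t\!\!\int_\TT1_S\frac{|J|^2}{\chi(\rho)}\ge\EE F(\rho(s)).
\]
In view of \eqref{EDI}, almost surely $J=0$ a.e.\ outside $S$ for times in $(s,T)$.

We can take $s=0$ in case (a), and $s$ arbitrarily small in case (b). Since $\nabla\Theta(\rho)=0$ a.e.\ outside $S$, we have $J=-\nabla\Theta(\rho)$ a.e.\ in $(0,T)\times\TT$. By Corollary \ref{cor_limits}, $\rho$ is almost surely the unique weak solution of \eqref{stefan}. The limit is thus deterministic and independent of the subsequence. This proves Theorem \ref{theorem}.\qed

\appendix
\section{Appendix}

We begin with the rigidity of equilibrium profiles. Its proof rests on the monotonicity of \eqref{generalized}. Step 2 below is a diffuse analogue of the use of inner parallel sets in the Heintze--Karcher inequality.

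\begin{proof}[Proof of Lemma \ref{lemma_rigid}]
By the symmetry $U\mapsto1-U$ it suffices to consider a nonconstant equilibrium profile with $\av U\ge\rho_l+\delta$, and to bound $L$ in terms of $\delta$. The constant $\lambda$ in \eqref{equil} is finite, and $U$ is Lipschitz continuous with a constant depending only on $\gamma$ and $\phi$. Put
\[
V(s)=W(s)-W(\rho_l)-\lambda\big(s-\tfrac12\big),\qquad \mathcal Aw=\gamma(w-\phi*w).
\]
Then \eqref{equil} reads $V'(U)+\mathcal AU=0$. Since $G$ is increasing and $\phi\ge0$, the infimum $w$ of any family of translates of $U$ satisfies $w\ge G(\lambda+h[w])$, that is,
\begin{equation}\label{super}
V'(w)+\mathcal Aw\ge0 .
\end{equation}
In particular $W'(\inf U)\ge\lambda$. Likewise $W'(\sup U)\le\lambda$.

It follows that $\lambda\ge\lambda_0:=W'(\rho_l+\delta)>0$ and $U\le\rho_+$, where $\rho_+>\rho_l$ solves $W'(\rho_+)=\lambda$. We have $W'<\lambda$ on $[\frac12,\rho_+)$. As $U$ is not constant, this forces $\inf U<\frac12$, and so $\lambda\le\lambda_1:=\max_{(0,1/2]}W'$. Note also that
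\begin{equation}\label{Vsign}
V\ge0\ \text{ on }[0,\tfrac12],\qquad V(\rho_+)\le V(\rho_l)<0 .
\end{equation}

\emph{Step 1: there is $R=R(\delta)$ such that every closed ball of radius $R$ contains a point where $U\le\frac12$.} Otherwise there are equilibrium profiles $U_n$ with constants in $[\lambda_0,\lambda_1]$, and points whose distance from the nonempty set $\{U_n\le\frac12\}$ tends to infinity. Translate a nearest point of this set to the origin. A subsequence converges locally uniformly to an equilibrium profile, again called $U$, with $\lambda\in[\lambda_0,\lambda_1]$. It satisfies $U(0)=\frac12$ and $U\ge\frac12$ on a half--space $\{y\cdot n\ge0\}$.

The function $w(s)=\inf\{U(y):y\cdot n\ge s\}$ is nondecreasing and Lipschitz. As $w(y\cdot n)$ is an infimum of translates of $U$, it satisfies \eqref{super}. Thus $W'(w(\infty))\ge\lambda$ and $w(\infty)\ge\frac12$, which gives $w(\infty)=\rho_+$. Also $w(-\infty)\le\frac12$. Integration by parts shows that for every $a\in\RR$
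\[
\int_\RR\big(2w(s)-w(s+a)-w(s-a)\big)w'(s)\,ds=0 .
\]
Since $\phi$ is even, this gives $\int(\mathcal Aw)w'\,ds=0$. Multiplying \eqref{super} by $w'\ge0$ and integrating, we find $V(\rho_+)\ge V(w(-\infty))$. This contradicts \eqref{Vsign}.

\emph{Step 2: a lower bound for the energy.} Put
\[
\mathcal E(w)=\av{V(w)+\tfrac12(w-\tfrac12)\mathcal Aw}.
\]
For bounded $f,g$ the evenness and the compact support of $\phi$ give
\[
\big|\av{f\mathcal Ag}-\av{g\mathcal Af}\big|\le\frac CL\norm f_\infty\norm g_\infty,\qquad
\av{f\mathcal Af}\ge-\frac CL\norm f_\infty^2 .
\]
The function $U_t(y)=\min_{|z|\le t}U(y+z)$ is Lipschitz in $(t,y)$, nonincreasing in $t$, and satisfies \eqref{super}. Hence for a.e.\ $t$
\[
\frac d{dt}\mathcal E(U_t)\le\av{\big(V'(U_t)+\mathcal AU_t\big)\partial_tU_t}+\frac CL\le\frac CL .
\]
By Step 1 we have $U_R\le\frac12$, so $\mathcal E(U_R)\ge-C/L$ by \eqref{Vsign}. Therefore
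\begin{equation}\label{Elow}
\mathcal E(U)\ge-C(1+R)/L .
\end{equation}

\emph{Step 3: an upper bound for the energy.} The equation for $U$ gives $\mathcal E(U)=\av{E(U)}$ with $E(s)=V(s)-\frac12(s-\frac12)V'(s)$. This function is concave, because $E''(s)=-\frac12(s-\frac12)W'''(s)$. Let $s=\av U\in[\rho_l,\rho_+]$. Then $0\le W'(s)\le\lambda$ and
\[
W(s)-W(\rho_l)\le(s-\rho_l)W'(s)\le\tfrac12(s-\rho_l)(W'(s)+\lambda).
\]
By Jensen's inequality,
\[
\mathcal E(U)\le E(s)=W(s)-W(\rho_l)-\tfrac12\big(s-\tfrac12\big)\big(W'(s)+\lambda\big)\le-\tfrac12\big(\rho_l-\tfrac12\big)\lambda_0 .
\]
Together with \eqref{Elow} this bounds $L$ in terms of $\delta$.
\end{proof}

The next estimate is a moving particle lemma in the spirit of \cite{SY,Qua}. We include a proof because the constant has to be independent of $\ell$.

\begin{lemma}\label{lemma_moving}
For every density $f$ and $|z|_\infty\le N/2$ we have $\sum_xD_{x,x+z}(f)\le C|z|^2\cD(f)$.
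\end{lemma}

\begin{proof}
Writing an exchange as a product of three gives $D_{xz}\le C(D_{xy}+D_{yz})$. So it suffices to treat $z=je$ with $j\le\ell$, and $z=m\ell e$.

In the first case the exchange is a product of $2j-1$ exchanges across bonds. Each changes $H$ by at most $C/\ell$, so all intermediate configurations have comparable probability. The Cauchy--Schwarz inequality gives $D_{x,x+z}\le Cj\sum_{b\subset[x,x+z]}D_b$.

In the second case fix all spins except those at $x_i=x+i\ell e$, $0\le i\le m$. The remaining configurations $\xi$ have weights proportional to $\exp\sum_ia_i\xi_i$, where $a_i=h_{x_i}\in[-\gamma,\gamma]$. At the cost of a bounded factor we replace $a_0$ and $a_m$ by $\gamma$. The conditional version of $D_{x_ix_j}$ is then comparable, up to a common normalization, to
\[
I_{ij}=\sum_{\xi:\ \xi_i=\xi_j=0}e^{\sum_ka_k\xi_k}\Big(\sqrt{f(\xi+1_i)}-\sqrt{f(\xi+1_j)}\Big)^2 ,
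\]
where $\xi+1_i$ has an additional particle at $x_i$. If $i<j<k$ and $a_j\le\min(a_i,a_k)$, then
\[
\frac{I_{ik}}{k-i}\le\frac{I_{ij}}{j-i}+\frac{I_{jk}}{k-j}.
\]
To see this, fix the other spins and use $(s+t)^2/(k-i)\le s^2/(j-i)+t^2/(k-j)$. With one particle on the three sites, the three weights agree. With two particles they are proportional to $e^{a_j}$, $e^{a_k}$ and $e^{a_i}$.

Starting from $[0,m]$, we split each interval at an interior index with maximal $a_j$. The condition on $a_j$ holds at every stage, so $I_{0m}\le m\sum_iI_{i,i+1}$. We apply the first case to each term and sum over $x$.
\end{proof}

Finally we record the two bounds behind the Lebowitz--Penrose theorem \cite{LP}, in the form used above.

\begin{lemma}\label{lemma_partition}
\begin{enumerate}
\item[(i)] For $\psi\in C(\TT)$,
\[
\limsup_{N\to\infty}N^{-d}\log\sum_\eta\exp\Big(\sum_x\psi(x/N)\eta_x-H(\eta)\Big)\le\int_\TT W^*(\psi)\,dy .
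\]
\item[(ii)] For a cube $B$ of side $L\ell$, uniformly in $0\le n\le|B|$,
\[
-\log Z_B(n)\le|B|\big(\Phi(n/|B|)+C/L+o(1)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cover all but $o(N^d)$ sites by disjoint cubes of side $k=\lfloor\sqrt\ell\rfloor$, with densities $s_i$. The smoothness of $\phi$ and $s_is_j\le\frac12(s_i^2+s_j^2)$ give $H\ge k^d\sum_i\frac\gamma2\chi(s_i)-o(N^d)$. A cube has at most $\exp(-k^d(s\log s+(1-s)\log(1-s)))$ configurations of density $s$. There are $e^{o(N^d)}$ choices for the $s_i$ and the uncovered spins. Maximizing over each $s_i$ gives the bound.

(ii) Let $s=n/|B|$. If $s\notin(\rho_v,\rho_l)$, let $\pi$ be the product measure on $B$ with density $s$. Otherwise let $\pi$ have density $\rho_v$ on a lexicographic initial segment of $B$ and $\rho_l$ on the rest, with $|\EE_\pi n_B-n|\le1$. All but a fraction $C/L$ of the sites have distance more than $\ell$ from the boundary of $B$ and from the jump of the density. Hence
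\[
\EE_\pi[H_B+\log\pi]\le|B|\big(\Phi(s)+C/L+o(1)\big).
\]
The Gibbs variational inequality, conditionally on $n_B$, bounds the left side from below by $-\EE_\pi\log Z_B(n_B)-\log(|B|+1)$. Finally $|\log Z_B(j+1)-\log Z_B(j)|\le\gamma+\log|B|$ and $\EE_\pi|n_B-n|\le C|B|^{1/2}$. So $n_B$ can be replaced by $n$ with an error $o(|B|)$.
\end{proof}

\end{document}
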